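\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\arraystretch}{1.3}

\begin{document}

\title[Rational curves and $r$-spin numbers]{Volume polynomials, rational
curves\\ and Witten's $r$-spin numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the multinomial distribution conjecture of Liu, Vakil and Xu for the
genus zero Gromov--Witten invariants of projective space
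(Corollary~\ref{main}). More precisely, these invariants are the coefficients
of a Lorentzian polynomial, and the same holds for all rational homogeneous
varieties and for hypersurfaces of index at least three (Theorem~\ref{gw}). We
determine exactly which invariants of projective space vanish, by showing that
the support of the polynomial is governed by the normal bundle of a general
curve (Theorem~\ref{support}, Corollary~\ref{nonzero}). In \S\ref{secspin} we
show that Witten's primary $r$-spin numbers are, up to an explicit factor,
Gromov--Witten invariants of $\PP^{r-2}$ with the same insertions. The main
tool is the theory of volume polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their study of Witten's $r$-spin numbers \cite{Wi}, Liu, Vakil and Xu
\cite[\S 6]{LVX} noticed that these numbers behave much like the numbers of
rational curves in projective space. They made parallel conjectures about the
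two.

We first fix notation. Let $H$ be the hyperplane class of $\PP^n$. The genus
zero Gromov--Witten invariants of degree $d$ are
$$
\langle m_1,\dots,m_s\rangle^{n}_{d}
=\int_{\Mbar_{0,s}(\PP^n,d)}\prod_{i=1}^s\ev_i^*H^{m_i}.
$$
They vanish unless
\begin{equation}\label{dim}
\sum_{i=1}^s m_i=n+(n+1)d+s-3 .
\end{equation}
It is proved in \cite{LVX} that they also vanish when $s=d+2$ and $d>1$. The
\emph{multinomial distribution conjecture} of that paper is the inequality
\begin{equation}\label{multi}
\langle m_1-1,m_2+1,m_3,\dots,m_s\rangle^n_d\ \geq\
\langle m_1,m_2,m_3,\dots,m_s\rangle^n_d\qquad\text{for } m_1>m_2 .
\end{equation}

Now fix $r\geq3$. For $s\geq3$ and $0\leq a_i\leq r-2$, let
$\langle\tau_{a_1}\cdots\tau_{a_s}\rangle$ be the integral of Witten's $r$-spin
class over $\Mbar_{0,s}$. It vanishes unless
\begin{equation}\label{dimspin}
\sum_{i=1}^s a_i=r(s-2)-2 .
\end{equation}
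For these numbers \cite{LVX} conjectures an integrality property, a vanishing
property, and the analogue of \eqref{multi}.

The three $r$-spin statements can be read off from a later formula of
Pandharipande, Pixton and Zvonkine \cite{PPZ}. For $d=1$ the invariants of
$\PP^n$ are Kostka numbers, and \eqref{multi} is classical. The log-concavity
of Kostka numbers is due to Huh, Matherne, M\'esz\'aros and St.~Dizier
\cite{HMMS}. We know of no earlier proof of \eqref{multi} in arbitrary degree.

We prove \eqref{multi} for all $n$ and $d$, by applying the
Khovanskii--Teissier inequalities in the form given by Br\"and\'en and Huh
\cite{BH}. We also complete the vanishing result of \cite{LVX}. For $n\geq2$
and $d\geq1$, an invariant satisfying \eqref{dim} and $1\leq m_i\leq n$ is zero
exactly when some $d+2$ of the $m_i$ have sum greater than $(d+1)n+d$. Finally
we explain the parallel between the two theories by the identity
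$$
\langle\tau_{a_1}\cdots\tau_{a_s}\rangle
=\frac{(s-3)!}{r^{s-3}}\,\langle a_1,\dots,a_s\rangle^{r-2}_{s-3}.
$$

These results fall short of the natural goal, which is an inequality like
\eqref{multi} for $r$-spin numbers with descendants in all genera. We prove
nothing about that problem. Our method needs an irreducible cycle, and we have
not constructed one representing Witten's class.

In \S\ref{secreview} we state the published results that we use. In
\S\ref{secfam} we prove a structure theorem for an arbitrary irreducible family
of curves, and in \S\ref{secmulti} we apply it to Gromov--Witten invariants.
Non-vanishing is treated in \S\ref{secsupport} and $r$-spin numbers in
\S\ref{secspin}. Appendix A contains a combinatorial lemma.

\section{Review: volume polynomials and stable maps}\label{secreview}

We work over $\CC$, with rational coefficients in homology. For
$m\in\mathbb N^s$ write $x^m=\prod x_i^{m_i}$ and $m!=\prod m_i!$. Let
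$\epsilon_1,\dots,\epsilon_s$ be the standard basis of $\mathbb Z^s$.

A set $J\subset\mathbb N^s$ is \emph{M-convex} if, whenever $m,m'\in J$ and
$m_i>m_i'$, there is an index $j$ with $m_j<m_j'$ and
$m-\epsilon_i+\epsilon_j\in J$. A homogeneous polynomial
$$
f=\sum_m c_m\frac{x^m}{m!},\qquad c_m\geq0,
$$
of degree $e$ is \emph{Lorentzian} if its support is M-convex and the Hessian
of each partial derivative of order $e-2$ has at most one positive eigenvalue.
The zero polynomial is allowed. We use the following facts.

\begin{enumerate}
\item[i)] \cite{BH} Partial derivatives of a Lorentzian polynomial are
Lorentzian. Its coefficients satisfy
\begin{equation}\label{lc}
c_m^2\geq c_{m+\epsilon_i-\epsilon_j}\,c_{m-\epsilon_i+\epsilon_j},
\end{equation}
where $c_m=0$ if $m$ has a negative entry.

\item[ii)] \cite[Theorem 4.6]{BH} If $h_1,\dots,h_s$ are nef divisors on an
irreducible projective variety $P$, then the \emph{volume polynomial}
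$\sum_m(\int_P\prod h_i^{m_i})\,x^m/m!$ is Lorentzian.

\item[iii)] \cite[Theorem A]{CCLMZ} Let $Y\subset(\PP^M)^s$ be an irreducible
closed subvariety, let $H_i$ be the hyperplane classes of the factors, and
suppose $\sum m_i=\dim Y$. Then $\int_Y\prod H_i^{m_i}>0$ if and only if
$$
\sum_{i\in I}m_i\leq\dim p_I(Y)\qquad\text{for all }I\subset\{1,\dots,s\},
$$
where $p_I$ is the projection to the factors in $I$.

\item[iv)] \cite{FP,KP} Let $X=G/P$ be a rational homogeneous variety. If
$\Mbar_{0,s}(X,\beta)$ is non-empty, it is smooth and irreducible of the
expected dimension, and its general point has smooth domain.

\item[v)] \cite{RY} Let $X\subset\PP^N$, $N\geq4$, be a general hypersurface of
degree at most $N-2$. Then $\Mbar_{0,0}(X,d)$ is irreducible of the expected
dimension for every $d\geq1$.

\item[vi)] \cite{Sa,Ra} Let $n\geq2$ and $d\geq1$. A general map
$\PP^1\to\PP^n$ of degree $d$ is an immersion. For $d\leq n$ its normal bundle
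is $\cO(d+2)^{\oplus(d-1)}\oplus\cO(d)^{\oplus(n-d)}$. For $d\geq n$ the
degrees of any two summands of its normal bundle differ by at most one.

\item[vii)] \cite[Theorem 2]{PPZ} If \eqref{dimspin} holds, then
\begin{equation}\label{ppz}
\langle\tau_{a_1}\cdots\tau_{a_s}\rangle=\frac{(s-3)!}{r^{s-3}}\,
\dim\Big[\bigotimes_{i=1}^s\Sym^{r-2-a_i}\CC^2\Big]^{SL_2}.
\end{equation}
\end{enumerate}

For $m,m'\in\mathbb N^s$ with the same sum, write $m'\preceq m$ if, for every
$k$, the sum of the $k$ largest entries of $m'$ is at most that of $m$. We use
the same notation for partitions, padded with zeros.

\begin{lemma}\label{sym}
Let $\sum c_mx^m/m!$ be a symmetric Lorentzian polynomial. If $m_1>m_2$, then
$c_{m-\epsilon_1+\epsilon_2}\geq c_m$. More generally, $c_{m'}\geq c_m$
whenever $m'\preceq m$.
\end{lemma}

The proof is in Appendix A.

\section{Irreducible families of curves}\label{secfam}

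Let $X$ be a smooth projective variety and $\beta\neq0$ a curve class. By a
\emph{family} we mean an integral closed substack
$B\subset\Mbar_{g,0}(X,\beta)$ whose general point has smooth domain. Let
$B_s\subset\Mbar_{g,s}(X,\beta)$ be the closure of the locus of members of $B$
with smooth domain and $s$ distinct markings. It is irreducible of dimension
$\dim B+s$, and is preserved by permutations of the markings. For classes
$\gamma_i\in H^{2*}(X)$ put
$$
\langle\gamma_1,\dots,\gamma_s\rangle_B
=\int_{[B_s]}\prod_{i=1}^s\ev_i^*\gamma_i .
$$
This is a symmetric function of the $\gamma_i$.

An incidence condition may cut an irreducible variety into several components.
The next lemma shows that this does no harm when $X$ is homogeneous. The
monodromy argument is a standard one; see \cite{GHMSW} for its use with volume
polynomials.

\begin{lemma}\label{cut}
Let $X=G/P$, with $G$ connected, and let $Z\subset X$ be an irreducible closed
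subvariety. Let $V$ be a smooth irreducible projective variety and
$\phi:V\to X$ a morphism. Then either $\phi^*[Z]=0$, or
$$
\phi^*[Z]\cap[V]=c\cdot u_*[V']
$$
for some integer $c>0$ and some morphism $u:V'\to V$ from a smooth irreducible
projective variety.
\end{lemma}

\begin{proof}
The map
$$
G\times V\to X\times V,\qquad (\gamma,v)\mapsto(\gamma^{-1}\phi(v),v)
$$
is smooth and surjective. Its fibers are isomorphic to $P$, which is connected.
Hence the preimage $I$ of $Z\times V$ is integral. Its class in $H^*(G\times V)$
is the pull-back of $[Z]$. Since $G$ is connected, this class restricts to
$\phi^*[Z]$ on each $\{\gamma\}\times V$.

Let $\tilde I\to I$ be a projective resolution. If $\gamma$ is a regular value
of $\tilde I\to G$, then by transversality $\phi^*[Z]\cap[V]$ is the
push-forward of the class of the fiber $\tilde I_\gamma$. This is zero if
$\tilde I\to G$ is not dominant.

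Otherwise let $\tilde I\to G'\to G$ be the Stein factorization. The variety $G'$
is irreducible, and $\tilde I\to G'$ is smooth over a dense open subset $U$,
which is connected. For general $\gamma$, the components of $\tilde I_\gamma$
are fibers over points of $U$. They therefore all have the same image in
$H_*(V)$. Take $V'$ to be one of them and $c$ to be their number.
\end{proof}

Let $E$ be a vector bundle of rank $\rho$ on $X$, let $p:\PP(E)\to X$ be the
bundle of its one-dimensional quotients, and let $h=c_1(\cO_{\PP(E)}(1))$. The
bundle $E$ is \emph{nef} if $h$ is nef. We write
$$
s_j(E)=p_*(h^{j+\rho-1})
$$
for its Segre classes. For a line bundle with first Chern class $H$ we have
$s_j=H^j$.

\begin{theorem}\label{structure}
Let $B$ be a family of curves of any genus in $X$, and let $E$ be a nef vector
bundle on $X$. Let $Z_1,\dots,Z_t$ be irreducible closed subvarieties of $X$.
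If $t>0$, assume that $X=G/P$. Then
$$
\Phi=\sum_{m\in\mathbb N^s}
\big\langle s_{m_1}(E),\dots,s_{m_s}(E),[Z_1],\dots,[Z_t]\big\rangle_B\,
\frac{x^m}{m!}
$$
is a symmetric Lorentzian polynomial.
\end{theorem}

\begin{proof}
Symmetry was noted above. The stack $B_{s+t}$ is proper, irreducible and
Deligne--Mumford. So there is a generically finite surjection
$V_0\to B_{s+t}$ from a smooth irreducible projective variety. Starting from
$V_0$, apply Lemma~\ref{cut} in turn to $(\ev_{s+j},Z_j)$ for $j=1,\dots,t$.
Either $\Phi=0$, or we obtain a smooth irreducible projective variety $V$ over
$B_{s+t}$ and a rational number $c>0$ such that
\begin{equation}\label{onV}
\Phi=c\sum_m\Big(\int_V\prod_{i=1}^s s_{m_i}(\ev_i^*E)\Big)\frac{x^m}{m!}.
\end{equation}

Let $Q$ be the fiber product over $V$ of the bundles $\PP(\ev_i^*E)$,
$1\leq i\leq s$. It is irreducible and projective, and its tautological
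divisors $h_1,\dots,h_s$ are nef. By (ii), their volume polynomial $f$ is
Lorentzian. We have
$$
\Big(\prod_{i=1}^s\partial_{x_i}^{\,\rho-1}\Big)f
=\sum_m\Big(\int_Q\prod_{i=1}^s h_i^{m_i+\rho-1}\Big)\frac{x^m}{m!}.
$$
Pushing forward to $V$ and using \eqref{onV}, we see that the right side is
$\Phi/c$. It is Lorentzian by (i).
\end{proof}

\section{The multinomial distribution}\label{secmulti}

Write $\langle\gamma_1,\dots,\gamma_s\rangle^X_\beta$ for the genus zero
Gromov--Witten invariants of $X$.

\begin{theorem}\label{gw}
Suppose that one of the following holds.
\begin{enumerate}
\item[a)] $X=G/P$, and $\sigma_{w_1},\dots,\sigma_{w_t}$ are Schubert classes.
\item[b)] $X\subset\PP^N$, $N\geq4$, is a smooth hypersurface of degree at most
$N-2$, and $t=0$.
\end{enumerate}
Let $E$ be any nef vector bundle in case {\rm(a)}, and $E=\cO_X(1)$ in case
{\rm(b)}. For $\beta\neq0$ put
$$
c_m=\big\langle s_{m_1}(E),\dots,s_{m_s}(E),
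\sigma_{w_1},\dots,\sigma_{w_t}\big\rangle^X_\beta .
$$
Then $\sum c_mx^m/m!$ is Lorentzian. In particular the $c_m$ satisfy
\eqref{lc}, and $c_{m'}\geq c_m$ whenever $m'\preceq m$.
\end{theorem}

\begin{proof}
We may assume that $\Mbar_{0,0}(X,\beta)$ is non-empty. In case (b) we may also
assume that $X$ is general, by deformation invariance. Let $B$ be
$\Mbar_{0,0}(X,\beta)$ with its reduced structure.

In case (a), fact (iv) says that $B$ is a family and that the virtual class of
$\Mbar_{0,s+t}(X,\beta)$ is $[B_{s+t}]$.

In case (b), $B$ is irreducible of the expected dimension by (v). It contains
maps with smooth domain, namely covers of a line, so it is a family. The
forgetful map $\Mbar_{0,s}(X,\beta)\to\Mbar_{0,0}(X,\beta)$ is flat with
irreducible general fiber. Hence $\Mbar_{0,s}(X,\beta)$ is irreducible of the
expected dimension, and its virtual class is a positive multiple of $[B_s]$.

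In both cases Theorem~\ref{structure} applies. The last sentence follows from
(i) and Lemma~\ref{sym}.
\end{proof}

\begin{corollary}\label{main}
The inequality \eqref{multi} holds for all $n$, $d$ and $s$. Moreover
$$
\big(\langle m_1,m_2,\dots\rangle^n_d\big)^2\geq
\langle m_1+1,m_2-1,\dots\rangle^n_d\;\langle m_1-1,m_2+1,\dots\rangle^n_d .
$$
\end{corollary}

\begin{proof}
For $d\geq1$ take $X=\PP^n$ and $E=\cO(1)$ in Theorem~\ref{gw}. For $d=0$ the
invariant depends only on $s$ and $\sum m_i$, and both statements are clear.
\end{proof}

\begin{corollary}\label{split}
For $d\geq1$ and $1\leq j\leq m_1$ we have
$$
\langle j,\,m_1+1-j,\,m_2,\dots,m_s\rangle^n_d\ \geq\
d\,\langle m_1,m_2,\dots,m_s\rangle^n_d .
$$
\end{corollary}

\begin{proof}
By the divisor equation, the right side equals
$\langle1,m_1,m_2,\dots,m_s\rangle^n_d$. Now apply \eqref{multi} repeatedly.
\end{proof}

\begin{example}
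Let $N_d(b)$ be the number of rational curves of degree $d$ in $\PP^3$ meeting
$b$ general points and $4d-2b$ general lines. Corollary~\ref{split}, with
$m_1=3$ and $j=2$, says that $N_d(b-1)\geq d\,N_d(b)$. The known values for
$d\leq3$ (see \cite{Va}) are in Table~\ref{tab}. Equality occurs for $d=1$,
$b=2$.
\end{example}

\begin{table}[!htp]
\centering
\caption{The numbers $N_d(b)$}\label{tab}
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$b$ & 0 & 1 & 2 & 3 & 4 & 5 & 6\\ \hline\hline
$d=1$ & 2 & 1 & 1 & & & & \\ \hline
$d=2$ & 92 & 18 & 4 & 1 & 0 & & \\ \hline
$d=3$ & 80160 & 9864 & 1312 & 190 & 30 & 5 & 1\\ \hline
\end{tabular}
\end{table}

\begin{example}
Let $X$ be a Grassmannian and $E$ the dual of the tautological subbundle. Then
$s_j(E)$ is the special Schubert class $\sigma_j$. So in every positive degree
the Gromov--Witten invariants of $X$ are log-concave, and obey the multinomial
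inequality, in their special Schubert insertions. The other insertions may be
arbitrary Schubert classes.
\end{example}

\begin{remark}
By Theorem~\ref{structure} and Lemma~\ref{sym}, the multinomial inequality holds
in every genus for the curves in any one family. It fails for the virtual
counts. The genus one, degree one invariants of $\PP^3$ are $-1/12$ times those
of genus zero \cite{Ge}. Thus the insertions $(3,1,2,2)$ give $-1/12$, while
$(2,2,2,2)$ give $-1/6$.
\end{remark}

\section{Non-vanishing and normal bundles}\label{secsupport}

Let $B$ be a family which is an irreducible component of
$\Mbar_{g,0}(X,\beta)$. Assume that its general member $f:C\to X$ is an
immersion whose normal bundle $N$ satisfies $H^1(C,N)=0$. Then the moduli stack
is smooth at $f$, with tangent space $H^0(C,N)$.

Choose general points $y_1,y_2,\dots$ of $C$, and put $D_k=y_1+\dots+y_k$ and
\begin{equation}\label{lambda}
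\lambda_k=h^0\big(N(-D_{k-1})\big)-h^0\big(N(-D_k)\big).
\end{equation}
The number $\lambda_k$ is the rank of the subsheaf of $N$ generated by
$H^0(N(-D_{k-1}))$. So the sequence is non-increasing, and
$\lambda=(\lambda_1,\lambda_2,\dots)$ is a partition of $\dim B$. If $C=\PP^1$
and $N=\bigoplus\cO(e_j)$, then $\lambda$ is the transpose of the partition with
parts $e_j+1$.

\begin{theorem}\label{support}
Let $H$ be an ample class on $X$, and let $m\in\mathbb N^s$ satisfy
$\sum m_i=\dim B+s$. Then $\langle H^{m_1},\dots,H^{m_s}\rangle_B>0$ if and only
if all $m_i\geq1$ and
$$
(m_1-1,\dots,m_s-1)\preceq\lambda .
$$
\end{theorem}

\begin{proof}
We first compute the dimension of the image of $\ev:B_k\to X^k$. Let $T$ be the
tangent space of $B_k$ at a general point $(f,y_1,\dots,y_k)$. There are exact
sequences
\begin{gather*}
0\to\bigoplus_iT_{y_i}C\to T\to H^0(C,N)\to0,\\
0\to\bigoplus_iT_{y_i}C\to\bigoplus_iT_{f(y_i)}X\to\bigoplus_iN_{y_i}\to0 .
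\end{gather*}
The differential of $\ev$ maps the first sequence to the second. It is the
identity on the left and restriction of sections on the right. So its rank is
$k+h^0(N)-h^0(N(-D_k))$. By generic smoothness and \eqref{lambda},
\begin{equation}\label{rank}
\dim\ev(B_k)=k+\lambda_1+\dots+\lambda_k .
\end{equation}

Replacing $H$ by a multiple, we may assume that it is the hyperplane class of
an embedding $X\subset\PP^M$. Let $Y=\ev(B_s)\subset(\PP^M)^s$. If $|I|=k$,
then $p_I(Y)=\ev(B_k)$. We claim that the invariant is positive if and only if
\begin{equation}\label{ineq}
\sum_{i\in I}(m_i-1)\leq\lambda_1+\dots+\lambda_{|I|}
\qquad\text{for all }I\subset\{1,\dots,s\}.
\end{equation}
If $\dim Y<\dim B_s$, the invariant is zero, and by \eqref{rank} the inequality
fails for $I=\{1,\dots,s\}$. If $\dim Y=\dim B_s$, the invariant is a positive
multiple of $\int_Y\prod H_i^{m_i}$, and the claim follows from (iii) and
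\eqref{rank}.

Finally, $\sum_i(m_i-1)=\sum_k\lambda_k$. If some $m_i=0$, then \eqref{ineq}
fails for the complement of $\{i\}$. If all $m_i\geq1$, then \eqref{ineq} is the
stated dominance condition.
\end{proof}

In genus zero, it follows that the numbers
$\langle H^{m_1},\dots,H^{m_s}\rangle_B$ determine the splitting type of $N$.
Indeed $\lambda$ is the unique maximal partition $\mu$ for which
$\langle H^{\mu_1+1},H^{\mu_2+1},\dots\rangle_B\neq0$.

\begin{corollary}\label{nonzero}
Let $n\geq2$ and $d\geq1$, and assume \eqref{dim}. Then
$\langle m_1,\dots,m_s\rangle^n_d\neq0$ if and only if $1\leq m_i\leq n$ for all
$i$, and
\begin{equation}\label{horn}
\sum_{i\in I}m_i\leq(d+1)n+d\qquad\text{whenever }|I|=d+2 .
\end{equation}
\end{corollary}

\begin{proof}
By (vi), Theorem~\ref{support} applies to $B=\Mbar_{0,0}(\PP^n,d)$. We have
$\lambda_1=n-1$, so the conditions $1\leq m_i\leq n$ are necessary. Assume them
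from now on.

If $d\geq n$, then (vi) gives $\lambda=(n-1,\dots,n-1,b)$ with $0\leq b<n-1$.
This dominates every partition of the same size with parts at most $n-1$. So the
invariant is non-zero. Condition \eqref{horn} also holds, because
$(d+2)n\leq(d+1)n+d$.

If $d\leq n$, then (vi) gives
$$
\lambda=(\underbrace{n-1,\dots,n-1}_{d+1},\,d-1,\,d-1).
$$
The inequalities \eqref{ineq} with $|I|\leq d+1$ follow from $m_i\leq n$. Those
with $|I|\geq d+3$ follow from $m_i\geq1$. For $|I|=d+2$ they read
$$
\sum_{i\in I}m_i\leq(d+2)+(d+1)(n-1)+(d-1)=(d+1)n+d .\qedhere
$$
\end{proof}

If $s=d+2$, then \eqref{dim} gives $\sum m_i=(d+1)n+2d-1$. So \eqref{horn} fails
when $d>1$, and we recover the vanishing theorem of \cite{LVX}. This accounts
for the zero in Table~\ref{tab}.

\begin{remark}
The link between normal bundles and incidence conditions is well known when $N$
is balanced. In particular, the case $d\geq n$ of Corollary~\ref{nonzero} can
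also be deduced from \cite{Ra,ALY}. Theorem~\ref{support} describes what happens
for an arbitrary $N$ with $H^1(N)=0$.
\end{remark}

\section{Witten's $r$-spin numbers on the small phase space}\label{secspin}

For $2\leq d\leq n$, the first non-zero invariants of $\PP^n$ have $d+3$
insertions. They have a closed formula.

\begin{proposition}\label{rnc}
Let $1\leq d\leq n$ and $s=d+3$. If $0\leq m_i\leq n$ and \eqref{dim} holds,
then
$$
\langle m_1,\dots,m_s\rangle^n_d
=\dim\Big[\bigotimes_{i=1}^s\Sym^{n-m_i}\CC^2\Big]^{SL_2}.
$$
\end{proposition}

\begin{proof}
Let $F$ be the variety of tuples $(\Lambda,p_1,\dots,p_s)$, where
$\Lambda\subset\PP^n$ is a $d$-plane and $p_i\in\Lambda$. A general map of
degree $d$ embeds $\PP^1$ as a rational normal curve in a $d$-plane. Exactly one
rational normal curve passes through $d+3$ general points of $\PP^d$. Hence
$\Mbar_{0,s}(\PP^n,d)$ is birational to $F$, compatibly with the maps to
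$(\PP^n)^s$, and we may compute the invariant on $F$.

The variety $F$ is a fiber product of $s$ projective bundles over the
Grassmannian $\mathbb G(d,n)$. Pushing forward gives
$$
\langle m_1,\dots,m_s\rangle^n_d
=\int_{\mathbb G(d,n)}\prod_{i=1}^s\sigma_{m_i-d},
$$
where $\sigma_j=0$ for $j<0$. Put $c=n-d$. By Pieri's rule this integral is a
Kostka number. It is the multiplicity of the weight $(m_i-d)_i$ in the
irreducible representation $U$ of $GL_s$ with highest weight
$(c,\dots,c,0,0)$.

The representation $U^*\otimes\det^{c}$ has highest weight $(c,c,0,\dots,0)$.
The weight $(m_i-d)_i$ of $U$ corresponds to its weight $(n-m_i)_i$. By Pieri's
rule again, the multiplicity of this weight equals the multiplicity of
$\det^c$ in the $GL_2$-module $\bigotimes\Sym^{n-m_i}\CC^2$. Since
$\sum(n-m_i)=2c$ by \eqref{dim}, this is the dimension of the space of
$SL_2$-invariants.
\end{proof}

\begin{theorem}\label{spin}
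Let $r\geq3$, $s\geq3$ and $0\leq a_i\leq r-2$. Then
\begin{equation}\label{same}
\langle\tau_{a_1}\cdots\tau_{a_s}\rangle
=\frac{(s-3)!}{r^{s-3}}\,\langle a_1,\dots,a_s\rangle^{r-2}_{s-3}.
\end{equation}
\end{theorem}

\begin{proof}
Put $n=r-2$ and $d=s-3$. Then \eqref{dim} and \eqref{dimspin} are the same
equation, and we may assume that it holds. Since $a_i\leq r-2$, it forces
$s\leq r+1$, that is, $d\leq n$. If $d=0$, both sides equal $1$. If $d\geq1$,
compare Proposition~\ref{rnc} with \eqref{ppz}.
\end{proof}

\begin{example}
Take $r=5$. One conic in $\PP^3$ meets three general points and two general
lines, and one twisted cubic passes through six general points. Accordingly
$$
\langle\tau_3^3\tau_2^2\rangle=\frac{2}{25},\qquad
\langle\tau_3^6\rangle=\frac{6}{125}.
$$
\end{example}

By \eqref{same}, each part of the $r$-spin conjecture of \cite{LVX} is a
special case of a statement about projective space. The number
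$r^{s-3}\langle\tau_{a_1}\cdots\tau_{a_s}\rangle/(s-3)!$ is an integer because
it counts curves. The vanishing for $a_i<s-3$ is the failure of \eqref{horn} for
the complement of $\{i\}$. The multinomial inequality is \eqref{multi}.

\begin{remark}
A different relation between the two theories was found by Janda \cite{Ja}, who
obtains the $r$-spin theory as a limit of the equivariant Gromov--Witten theory
of $\PP^{r-2}$. The identity \eqref{same} involves a single non-equivariant
invariant, but concerns only primary numbers in genus zero.
\end{remark}

\appendix

\section{Symmetric Lorentzian polynomials}

We prove Lemma~\ref{sym}. Suppose $m_1>m_2$. There is nothing to prove if
$c_m=0$, so assume $c_m>0$. Put $\ell=m_1-m_2$ and
$$
b_j=c_{m-j\epsilon_1+j\epsilon_2},\qquad 0\leq j\leq\ell .
$$
By symmetry, $b_\ell=b_0>0$.

Suppose that $b_j>0$ for some $j<\ell$. Apply M-convexity, with $i=1$, to the
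indices of $b_j$ and $b_\ell$. They differ only in the first two entries, so
$b_{j+1}>0$. Hence all the $b_j$ are positive.

By \eqref{lc}, the function $j\mapsto\log b_j$ is concave. It takes the same
value at the two ends of the interval. Therefore $b_1\geq b_0$, which is the
first assertion.

If $m'\preceq m$, then by Muirhead's lemma $m'$ is obtained from $m$ by
permutations and by repeatedly moving a unit from a larger entry to a smaller
one. The second assertion follows. \qed

\end{document}
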